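# A short proof of the existence of super-expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit 3-regular graphs that satisfy a Poincaré inequality, uniformly in their size, for every super-reflexive Banach space and for every Banach space of nontrivial type. Each graph is a union of cycles together with a perfect matching given by a one-line recursion. The proof is self-contained. Beyond the definitions, it uses only averaging, the triangle inequality and Cauchy–Schwarz.

## 1. Introduction

For a finite regular graph $G=(V,E)$ and a Banach space $(X,|\cdot|)$, let $\gamma(G,X)$ be the least $\gamma\in[0,\infty]$ such that every $f:V\to X$ satisfies

$$
\frac1{|V|^2}\sum_{x,y\in V}|f(x)-f(y)|^2\le\frac{\gamma}{|E|}\sum_{\{x,y\}\in E}|f(x)-f(y)|^2 .
$$

This is the quantity $\gamma(A_G,\|\cdot\|_X^2)$ of Mendel and Naor [MN].

The space $X$ is *super-reflexive* if it has an equivalent uniformly convex norm. It has *nontrivial type* if there are $p\in(1,2]$ and $T<\infty$ such that every finite sequence in $X$ satisfies

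$$
\Big(\mathbb E\Big|\sum_l\epsilon_lx_l\Big|^2\Big)^{1/2}\le T\Big(\sum_l|x_l|^p\Big)^{1/p}.
$$

Here the $\epsilon_l$ are independent uniform signs. Throughout, $\mathbb E$ is a uniform average over a finite set.

**Theorem.** *The graphs $G_1,G_2,\dots$ of Section 2 are simple, connected and 3-regular, and their sizes tend to infinity. If $X$ is super-reflexive, or has nontrivial type, then*

$$
\sup_n\gamma(G_n,X)<\infty .
$$

The graphs do not depend on $X$. The super-reflexive case is the existence of *super-expanders*, which is Theorem 1.1 of [MN].

### Previous proofs

I know of two earlier routes to super-expanders.

The first goes through rigidity of groups. Lafforgue [L1] gave the first construction, using strong Banach property (T) for $\mathrm{SL}_3$ over a non-Archimedean local field and finite quotients of a lattice. He extended it to all spaces of nontrivial type in [L2], and Liao [Li] treated other higher-rank groups. Oppenheim obtained super-expanders from $\mathrm{SL}_3(\mathbb Z)$ [O1] and from Steinberg groups [O2], by combining averaging estimates in Heisenberg subgroups around a root system. See [LS, Y] for further rigidity theorems. The warped-cone constructions, such as [LV, S], take a group with Banach property (T) as input.

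The second route is the combinatorial one of [MN]. It uses:

- a nonlinear spectral calculus, derived from metric Markov cotype, which rests on Pisier's renorming theorem and martingale inequality;
- base graphs built from good linear codes and heat semigroup estimates, which rest on Pisier's $K$-convexity theorem;
- a zigzag iteration, followed by a second iteration that makes the degree independent of $X$.

For some classes of spaces, such as Banach lattices of finite cotype, every expander works; see [P] and its references. To my knowledge this is still open for general super-reflexive spaces.

### What is new

The existence statement is due to the authors above. The contribution here is the construction and its short proof. The proof uses no property (T), none of the three ingredients just listed apart from the definition of the zigzag product, and no quoted theorem. It still covers nontrivial type. It rests on two observations.

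1. Adding a random low-rank matrix over $\mathbb F_2$ approximates full averaging in operator norm on $X$-valued functions, with a very small error (Lemma 3). This follows from expanding one matrix product.
2. These errors are summable over dyadic matrix sizes. So a single chain of zigzag products can be analysed by a telescoping sum, with no powering or Cesàro averaging of the graphs. For a given $X$, the finitely many levels with large error cost only paths of bounded length (Lemma 1).

Operator norms were considered in [MN, Remark 1.11], where the authors note that they lack a sub-multiplicative zigzag estimate for them. With summable errors, the obvious additive estimate suffices.

### Borrowed ideas

Recursion (1) is the rotation map of the zigzag product of Reingold, Vadhan and Wigderson [RVW]. Comparing the small graph with full averaging follows [RV, RTV]. Replacement products, and their iteration with graphs of decreasing size, go back to Gromov [G].

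Cancellation in vector-valued Fourier sums and Cauchy sequences of averaging operators are central to [L1, L2], and the sign $(-1)^{\alpha\cdot\beta}$ in Lemma 3 is a simple relative of the Heisenberg commutators in [O1, LS]. The random shift in that lemma is the self-correction trick of [BLR]. Condition (2) is a form of Beck's $B$-convexity [B].

## 2. The graphs

All matrices have entries in $\mathbb F_2$. For $k\ge0$ put $r_k=2^{k+3}$. Let $M_k$ be the additive group of $r_k\times r_k$ matrices, and let $A_k$ be the set of pairs $(u,v)$ of $r_{k+1}\times2^k$ matrices. Define

$$
\varphi:A_k\to M_{k+1},\qquad\varphi(u,v)=uv^{\mathsf T}.
$$

We need two facts.

- Since $r_k^2=4\cdot r_{k+1}2^k$, regrouping entries identifies $M_k$ with $A_k\times A_k$. Fix such an identification.
- Every $z\in M_{k+1}$ is a sum of 16 values of $\varphi$. Indeed, $z=\sum_{i=1}^{16}u_iv_i^{\mathsf T}$, where $u_i$ and $v_i$ are the $i$-th blocks of $2^k$ columns of $z$ and of the identity matrix $I$.

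Fix $n\ge1$ and put $\Omega_k=M_k\times\dots\times M_n$. For $y\in\Omega_k$ and $z\in M_k$, write $y+z$ for the result of adding $z$ to the first coordinate of $y$. For $k<n$ we have $\Omega_k=A_k\times A_k\times\Omega_{k+1}$. Define $Z_k:\Omega_k\to\Omega_k$ by $Z_n(y)=y+I$ and

$$
Z_k(a,b,y)=\big(b,\ a,\ Z_{k+1}(y+\varphi(a))+\varphi(b)\big)\qquad(0\le k<n).\tag{1}
$$

Applying (1) twice shows, by downward induction, that every $Z_k$ is an involution.

**Definition.** The graph $G_n$ has vertex set $V=\Omega_0=M_0\times\dots\times M_n$. For each $y\in\Omega_1$, join the $2^{64}$ points of $M_0\times\{y\}$ in a cycle, in lexicographic order. Then join each $x\in V$ to $Z_0(x)$.

The map $Z_0$ changes the last coordinate by $I+\varphi(a)+\varphi(b)$ for some $a,b\in A_{n-1}$. This is nonzero, because $\varphi(a)+\varphi(b)$ has rank at most $2^n<r_n$. So $Z_0$ is a perfect matching whose edges join distinct cycles, and $G_n$ is simple and 3-regular. Clearly $|V|\to\infty$ as $n\to\infty$.

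Write vertices as $x=(x_0,\dots,x_n)$ and let $d$ be the graph distance. We also regard $Z_k$ as a permutation of $V$ that leaves $x_0,\dots,x_{k-1}$ unchanged. Put $L_k=2^{64}\cdot96^k$, which does not depend on $n$.

**Lemma 1.** *Let $0\le k\le n$ and $x,x'\in V$.*

1. *If $x_j=x'_j$ for all $j>k$, then $d(x,x')\le L_k$.*
2. *$d(x,Z_k(x))\le L_k$.*

*Proof.* For $k=0$ both claims follow from the definition. Assume them for some $k<n$, and write vertices as $(w,y)$ with $w\in M_0\times\dots\times M_k$ and $y\in\Omega_{k+1}$.

Starting from $(w,y)$, change coordinate $k$ to $(0,b)$, apply $Z_k$, and change coordinates $0,\dots,k$ to $w'$. Since $\varphi(0)=0$, this gives

$$
d\big((w,y),\ (w',Z_{k+1}(y)+\varphi(b))\big)\le3L_k\qquad\text{for all }w,w',y\text{ and }b\in A_k.
$$

Taking $b=0$ and $w'=w$ proves the second claim for $k+1$.

Now make this move twice, first with $b=0$ and then with an arbitrary $b$. As $Z_{k+1}$ is an involution, we get from $(w,y)$ to $(w',y+\varphi(b))$ in at most $6L_k$ steps. Sixteen such double moves add any prescribed matrix to coordinate $k+1$. This proves the first claim for $k+1$. ∎

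The case $k=n$ shows that $G_n$ is connected.

## 3. Adding a random low-rank matrix

The only property of $X$ that we use is that, for some integer $m\ge1$ and some $\eta\in(0,1)$,

$$
\mathbb E\Big|\sum_{l=1}^m\epsilon_lx_l\Big|^2\le\eta^2m\sum_{l=1}^m|x_l|^2\qquad\text{for all }x_1,\dots,x_m\in X.\tag{2}
$$

**Lemma 2.** *Uniformly convex spaces and spaces of nontrivial type satisfy (2).*

*Proof.* In the second case, Hölder's inequality gives (2) with $\eta=Tm^{1/p-1}$, which is less than 1 for large $m$.

If $X$ is uniformly convex, there is $\delta\in(0,1)$ such that $\min(|x+y|,|x-y|)\le2-\delta$ for all unit vectors $x,y$. Let $0\le t\le1$. One of the two vectors $x\pm ty=(1-t)x+t(x\pm y)$ has norm at most $1+t-\delta t$, and the other has norm at most $1+t$. By homogeneity and symmetry, (2) holds with $m=2$ and

$$
\eta^2=\max_{0\le t\le1}\frac{(1+t)^2+(1+t-\delta t)^2}{4(1+t^2)} .
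$$

The ratio is $1/2$ at $t=0$. For $t>0$ its numerator is less than $2(1+t)^2\le4(1+t^2)$. So $\eta<1$. ∎

Passing to an equivalent norm does not affect the finiteness of $\sup_n\gamma(G_n,X)$. We may therefore assume (2) from now on. Put

$$
\theta=1-2^{-m}m(1-\eta)\in(0,1).
$$

For an $X$-valued function $f$ on a finite set, let $\|f\|=(\mathbb E|f|^2)^{1/2}$. Composition with a permutation is an isometry for this norm, so any average of such operators is a contraction. Applying (2) pointwise and averaging shows that $\|\cdot\|$ also satisfies (2).

**Lemma 3.** *Let $M$ be the group of $r\times r$ matrices. For $f:M\to X$ define*

$$
S_sf(z)=\mathbb E_{u,v}\,f(z+uv^{\mathsf T}),
$$

*where $u,v$ are independent uniform $r\times s$ matrices. Then*

$$
\|S_sf-\mathbb Ef\|\le r^2\,\theta^{\lfloor s/m\rfloor}\|f\| .
$$

*Proof.* Write $\tau_zf=f(\cdot+z)$. Call $g$ *odd* if $\tau_wg=-g$ for some matrix unit $w=e_ie_j^{\mathsf T}$.

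*Step 1: $f-\mathbb Ef$ is a sum of $r^2$ odd functions of norm at most $\|f\|$.* List the matrix units as $w_1,\dots,w_{r^2}$. Put $f_0=f$ and $f_l=\frac12(f_{l-1}+\tau_{w_l}f_{l-1})$. Then $\|f_l\|\le\|f\|$ and $f_{r^2}=\mathbb Ef$. Each difference $f_{l-1}-f_l=\frac12(f_{l-1}-\tau_{w_l}f_{l-1})$ is odd and has norm at most $\|f\|$.

*Step 2: $\|S_mg\|\le\theta\|g\|$ for odd $g$.* Suppose $\tau_{e_ie_j^{\mathsf T}}\,g=-g$. For column vectors $\alpha,\beta\in\mathbb F_2^m$, the pair $(u+e_i\alpha^{\mathsf T},\,v+e_j\beta^{\mathsf T})$ has the same distribution as $(u,v)$, and

$$
(u+e_i\alpha^{\mathsf T})(v+e_j\beta^{\mathsf T})^{\mathsf T}=uv^{\mathsf T}+e_i(v\alpha)^{\mathsf T}+(u\beta)e_j^{\mathsf T}+(\alpha\cdot\beta)\,e_ie_j^{\mathsf T}.
$$

Put $g_{u,\beta}=\tau_{(u\beta)e_j^{\mathsf T}}\,g$, which has norm $\|g\|$. Averaging over $\alpha$ and $\beta$ gives

$$
S_mg=\mathbb E_{u,v,\alpha}\ \tau_{uv^{\mathsf T}+e_i(v\alpha)^{\mathsf T}}\Big[2^{-m}\sum_{\beta}(-1)^{\alpha\cdot\beta}g_{u,\beta}\Big].
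$$

Hence

$$
\|S_mg\|\le2^{-m}\,\mathbb E_u\mathbb E_\alpha\Big\|\sum_\beta(-1)^{\alpha\cdot\beta}g_{u,\beta}\Big\| .
$$

Fix $u$. The $m$ terms in which $\beta$ is a standard basis vector carry the independent uniform signs $(-1)^{\alpha_1},\dots,(-1)^{\alpha_m}$. By (2) and Cauchy–Schwarz, their sum has expected norm at most $\eta m\|g\|$. Each of the other $2^m-m$ terms has norm $\|g\|$. So

$$
\|S_mg\|\le2^{-m}(\eta m+2^m-m)\|g\|=\theta\|g\|.
$$

*Step 3: iteration.* The matrix $uv^{\mathsf T}$ is the sum of the $s$ independent products of corresponding columns, so $S_s=S_1^s$. The contraction $S_1$ commutes with translations, so it preserves oddness. Step 2 therefore gives $\|S_sg\|\le\theta^{\lfloor s/m\rfloor}\|g\|$ for odd $g$. Since $S_sf-\mathbb Ef=S_s(f-\mathbb Ef)$, Step 1 finishes the proof. ∎

## 4. Proof of the theorem

Consider the following contractions on functions $f:V\to X$.

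- $P_k$ averages over the coordinate $x_k$, and $Q_k=P_0P_1\cdots P_k$.
- $U_kf=f\circ Z_k$.
- For $k<n$, $H_k$ averages over adding $\varphi(a)$ to $x_{k+1}$, with $a$ uniform in $A_k$.

Apply Lemma 3 in coordinate $k+1$ with the other coordinates fixed, then square and average over those coordinates. This gives the operator norm bound

$$
\|H_k-P_{k+1}\|\le\varepsilon_k,\qquad\text{where }\ \varepsilon_k=4^{k+4}\,\theta^{\lfloor2^k/m\rfloor}.\tag{3}
$$

The series $\sum_k\varepsilon_k$ converges. Fix $K$, depending only on $m$ and $\eta$, such that $\sum_{k\ge K}\varepsilon_k\le\frac14$.

**Telescoping.** Put $B_k=Q_kU_kQ_k$, so that $B_nf=\mathbb Ef$. We claim that for $k<n$,

$$
B_k=H_kU_{k+1}H_kQ_k\qquad\text{and}\qquad B_{k+1}=P_{k+1}U_{k+1}P_{k+1}Q_k.\tag{4}
$$

For the first identity, note that $g=Q_kf$ depends only on $y=(x_{k+1},\dots,x_n)$. By (1),

$$
(Q_kU_kg)(y)=\mathbb E_{a,b}\ g\big(Z_{k+1}(y+\varphi(a))+\varphi(b)\big)=(H_kU_{k+1}H_kg)(y).
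$$

The second identity holds because $Q_{k+1}=P_{k+1}Q_k$, and the projection $Q_k$ commutes with $P_{k+1}$ and $U_{k+1}$, which act on other coordinates.

Replacing the two factors $H_k$ in (4) by $P_{k+1}$, one at a time, we get $\|B_k-B_{k+1}\|\le2\varepsilon_k$ from (3).

Now set $k=\min(K,n)$ and let $f:V\to X$. Subtracting a constant, we may assume $\mathbb Ef=0$. Then

$$
\|B_kf\|=\|(B_k-B_n)f\|\le2\sum_{k\le j<n}\varepsilon_j\|f\|\le\tfrac12\|f\|,
$$

where the sum is empty if $k=n$. Therefore

$$
\|f\|\le2\|f-B_kf\|.\tag{5}
$$

**Short paths.** Let $L=3L_K$. By Lemma 1, $B_kf(x)$ is an average of values $f(x')$ with $d(x,x')\le L$. Cauchy–Schwarz along a shortest path from $x$ to $x'$ gives

$$
|f(x)-B_kf(x)|^2\le\max_{d(x,x')\le L}|f(x)-f(x')|^2\le L\sum_{\substack{\{y,z\}\in E\\ d(x,y),\,d(x,z)\le L}}|f(y)-f(z)|^2 .
$$

A ball of radius $L$ in a 3-regular graph has at most $4^L$ vertices, so each edge appears on the right for at most $4^L$ choices of $x$. Average over $x$, and use (5) and $|E|=\frac32|V|$:

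$$
\frac1{|V|^2}\sum_{x,y\in V}|f(x)-f(y)|^2\le4\|f\|^2\le16\|f-B_kf\|^2\le\frac{24L\,4^L}{|E|}\sum_{\{y,z\}\in E}|f(y)-f(z)|^2 .
$$

Thus $\gamma(G_n,X)\le24L\,4^L$ for every $n$, and $L$ depends only on $m$ and $\eta$. ∎

**Remark.** No attempt has been made to optimize the constants. The proof uses the linear structure of $X$, and it does not recover the nonlinear spectral calculus of [MN] or the group rigidity theorems cited above, which have other applications.

## References

These are cited for history and credit. No result from them is used in the proof.

[B] A. Beck, *A convexity condition in Banach spaces and the strong law of large numbers*, Proc. Amer. Math. Soc. 13 (1962).

[BLR] M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).

[G] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983).

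[L1] V. Lafforgue, *Un renforcement de la propriété (T)*, Duke Math. J. 143 (2008).

[L2] V. Lafforgue, *Propriété (T) renforcée banachique et transformation de Fourier rapide*, J. Topol. Anal. 1 (2009).

[Li] B. Liao, *Strong Banach property (T) for simple algebraic groups of higher rank*, arXiv:1301.1861.

[LS] T. de Laat, M. de la Salle, *Actions of higher rank groups on uniformly convex Banach spaces*, arXiv:2303.01405.

[LV] T. de Laat, F. Vigolo, *Superexpanders from group actions on compact manifolds*, Geom. Dedicata 200 (2019).

[MN] M. Mendel, A. Naor, *Nonlinear spectral calculus and super-expanders*, Publ. Math. IHÉS 119 (2014); arXiv:1207.4705.

[O1] I. Oppenheim, *Banach property (T) for $\mathrm{SL}_n(\mathbb Z)$ and its applications*, arXiv:2207.04407.

[O2] I. Oppenheim, *Banach fixed point property for Steinberg groups over commutative rings*, arXiv:2307.11064.

[P] A. R. Polavarapu, *Linear cotype bounds for nonlinear spectral gaps of scalar expanders*, arXiv:2611.05649.

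[RTV] O. Reingold, L. Trevisan, S. Vadhan, *Pseudorandom walks on regular digraphs and the RL vs. L problem*, STOC 2006.

[RV] E. Rozenman, S. Vadhan, *Derandomized squaring of graphs*, RANDOM 2005.

[RVW] O. Reingold, S. Vadhan, A. Wigderson, *Entropy waves, the zig-zag graph product, and new constant-degree expanders*, Ann. of Math. 155 (2002).

[S] D. Sawicki, *Super-expanders and warped cones*, Ann. Inst. Fourier 70 (2020).

[Y] J. Yao, *Strong Banach property (T) for $\mathrm{SL}_3(\mathbb R)$*, arXiv:2611.30842.
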